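\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\KL}{KL}

\title{Random lattice permutations in higher dimensions:\\ classifying Gibbs measures with local swaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spatial random permutations are a basic model for the exchange cycles of a Bose gas. We study the Gibbs measures on permutations of $\Z^d$ with formal energy $\alpha\sum_x|\si(x)-x|^2$. Biskup and Richthammer classified these measures for $d=1$ and left higher dimensions open. We solve the classification problem for translation-invariant measures, in every dimension $d\ge2$ and for every $\alpha>0$. For each $v\in\R^d$, exactly one ergodic Gibbs measure has mean jump $v$, and there are no other ergodic Gibbs measures. No moment assumption is needed. From this we deduce that the measures on large tori converge, and that the free energy is continuously differentiable in $\alpha$. The proofs start from a one-step decrease property of swaps that Mazumder and Wang used for regression with mismatched data.
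\end{abstract}

\section{Introduction}

Random permutations with a spatial structure go back to Feynman's description of the Bose gas \cite{Fey}. In the lattice version \cite{GRU,BU}, a permutation $\si$ of $\Z^d$ receives the formal weight
\begin{equation}\label{model}
\exp\Big(-\alpha\sum_{x\in\Z^d}|\si(x)-x|^2\Big),
\end{equation}
where $\alpha>0$. The equilibrium states of the infinite system are the Gibbs measures for \eqref{model}, and the first task is to list them. The difficulty is that bijectivity imposes a hard constraint of infinite range on the jumps $\si(x)-x$.

Infinite-volume measures were first constructed by Fichtner \cite{Fic}, at low density. Gandolfo, Ruiz and Ueltschi \cite{GRU} asked about the infinite-volume limit of \eqref{model} and the regularity of its free energy. Biskup and Richthammer \cite[Section 1.2]{BR} posed the problem of classifying the Gibbs measures and solved it for $d=1$: the extremal measures are indexed by an integer, the net number of jumps over a point. They explain in \cite[Remark 2.18]{BR} why their method fails for $d\ge2$. Betz \cite[Section 3]{Betz} proved that the measures on tori have subsequential limits in all dimensions. He left open their uniqueness and their Gibbs property, and predicted a family of Gibbs measures characterized by a winding vector. For large $\alpha$, Armend\'ariz et al.\ \cite{AFGL} construct a Gibbs measure that is unique among those with only finite cycles, and obtain others from it by integer shifts. Recent work concerns localization of cycles for $d=1$ \cite{DH} and long-range order for certain classes of weights \cite{KTW}.

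We know of no classification for any $d\ge2$ and any $\alpha$. This paper gives one for translation-invariant measures, for all $d\ge2$ and $\alpha>0$. The ergodic Gibbs measures are in bijection with $\R^d$ through their mean jump, which we call the \emph{flux}. In particular, the flux is no longer quantized. We also show that the torus measures converge to the Gibbs measure of flux zero, and that there is no first-order transition in $\alpha$. Classifications of this kind are known for convex gradient models \cite{FS,She} and planar dimers \cite{She}. Their proofs use a height function with convex interactions, which our model does not have.

Our starting point is the one-step decrease lemma of Mazumder and Wang \cite[Lemma 3.2]{MW}. For a permutation of points on a line, the cycle through the longest jump must come back across the midpoint of that jump. Swapping the two crossing jumps lowers the quadratic cost by at least half of the largest squared length. We use a swap at the midpoint to exclude very long jumps in $\Z^d$, and uncrossing along lines to pass between boundary conditions. Then, as in \cite{MW}, we follow the cycles of one permutation relative to another, and use swaps to cut and reconnect them.

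We combine this with the random flipping of infinite paths, a device of Sheffield \cite{She} and of Chandgotia, Sheffield and Wolfram \cite{CSW}. The latter use it, together with a patching theorem, to prove strict concavity of the entropy of three-dimensional dimers. Their argument compares the slopes of paths, so it does not separate two measures of equal flux. Our main new step, Theorem~\ref{thm:unique}, does.

\medskip
\noindent\textbf{Notation and preliminaries:}
We write $\eta(x)=\si(x)-x$, $H_\La(\si)=\sum_{x\in\La}|\eta(x)|^2$, and $\si_\La$ for the restriction of $\si$ to $\La$. Let $\La_L=[-L/2,L/2)^d\cap\Z^d$ and $z_\alpha=\sum_{u\in\Z^d}e^{-\alpha|u|^2}$. The shifts are $(\theta_y\si)(x)=\si(x+y)-y$, and \emph{ergodic} means invariant and ergodic under them. Shannon entropy and relative entropy are denoted by $\Ent$ and $\KL$. Convergence of measures means weak convergence of the law of $\eta$.

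For finite sets $\La,T$ of equal size, let $\gamma_{\La,T}$ be the law on bijections $\beta:\La\to T$ with probabilities $e^{-\alpha H_\La(\beta)}/Z(\La,T)$. A law on permutations of $\Z^d$ is \emph{Gibbs} if, for every finite $\La$, the conditional law of $\si_\La$ given $\si_{\La^c}$ is $\gamma_{\La,\si(\La)}$. A law on pairs $(\si,\si')$ is Gibbs if the corresponding conditional law is $\gamma_{\La,\si(\La)}\otimes\gamma_{\La,\si'(\La)}$.

\section{Swaps and flips}\label{sec:moves}

Here we describe the moves used in the proofs. Let $\Pb$ be a Gibbs law on permutations or on pairs. Let $\Psi$ be a measurable map, defined on an event $D$, that changes finitely many jumps of each configuration. Let $\kappa$ be the resulting ratio of new to old weight. If $\Psi$ is at most $k$-to-one, then
\begin{equation}\label{cov}
\Ex[\kappa\,\one_D]\le k\,\Pb(\Psi(D)),\qquad\text{with equality if }k=1.
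\end{equation}
To see this, split $D$ into countably many pieces according to the old and new values of the changed jumps, and apply the Gibbs property to each piece. Conversely, \eqref{cov} implies the Gibbs property. The definition in \cite{BR} is equivalent to \eqref{cov} for the same reason, so it agrees with ours.

The \emph{swap} at $x,y$ replaces $\si$ by $\si\circ(x\;y)$. It lowers the sum of squared jumps by
\begin{equation}\label{swap}
2\la y-x,\ \si(x)-\si(y)\ra .
\end{equation}

We also view $\si$ as a perfect matching between two copies of $\Z^d$, called rows and columns, with edges $(x,\si(x))$. A pair $\omega=(\si,\si')$ is then a graph with edges of two colours. Its components are alternating cycles and two-way infinite paths, and their sets of rows are the orbits of
\[
\tau=(\si')^{-1}\circ\si .
\]
To \emph{flip} an orbit is to exchange $\si(x)$ and $\si'(x)$ for all its rows $x$. This produces another pair of permutations, and replaces $\tau$ by $\tau^{-1}$ on that orbit.

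Let $\mu,\mu'$ be Gibbs and $\Pb=\mu\otimes\mu'$. Flipping all orbits contained in $\La_L$ is an involution with $\kappa=1$, so it preserves $\Pb$. Letting $L\to\infty$, so does flipping all finite orbits. Flipping every orbit exchanges $\si$ and $\si'$. Hence, if $\omega^*=(\si^*,\si'^*)$ is obtained by flipping all infinite orbits,
\begin{equation}\label{star}
\omega^*\ \text{ has law }\ \mu'\otimes\mu .
\end{equation}
We write $\widetilde\Pb$ for the law obtained from $\Pb$ by flipping each infinite orbit independently with probability $1/2$. It is translation-invariant if $\Pb$ is.

\section{Classification of the Gibbs measures}

Section~\ref{sec:main} states the results and Section~\ref{sec:proofs} proves the main theorems. The technical estimates are in the appendix. Throughout, $d\ge2$ and $\alpha>0$.

\subsection{Main results}\label{sec:main}

We begin with a version in $\Z^d$ of the lemma of \cite{MW}.

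\begin{lemma}\label{lem:step}
(One-step decrease) Let $\eta(x)=u\ne0$. If $y$ and $\si(y)$ both lie within distance $|u|/8$ of $x+u/2$, then the swap at $x,y$ lowers the sum of squared jumps by at least $|u|^2/5$.
\end{lemma}

\begin{proof}
Both vectors in \eqref{swap} are within $|u|/8$ of $u/2$. So \eqref{swap} is at least $2(\frac14-\frac1{16}-\frac1{16}-\frac1{64})|u|^2\ge|u|^2/5$.
\end{proof}

For a general permutation a suitable $y$ need not exist, which is the obstacle noted in \cite{BR}. Under an ergodic measure it does exist for very long jumps. Call $\si$ \emph{sublinear} if $|\eta(x)|=o(|x|)$ as $|x|\to\infty$. In that case $\si^{-1}$ is sublinear too.

\begin{proposition}\label{prop:jumps}
(Size of the jumps) Under any ergodic Gibbs measure,

(a) $\si$ is almost surely sublinear;

(b) $\Ex|\eta(0)|^2<\infty$.
\end{proposition}

For a translation-invariant $\mu$ with $\Ex|\eta(0)|^2<\infty$, define the flux $v(\mu)=\Ex\,\eta(0)$ and the free energy
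\[
f(\mu)=\lim_{L\to\infty}L^{-d}F_{\La_L}(\mu),\qquad F_\La(\mu)=\alpha\,\Ex H_\La(\si)-\Ent(\si_\La).
\]
We set $F_\La=f=\infty$ if the second moment is infinite. Let $s(v)=\inf\{f(\mu):v(\mu)=v\}$. For $\lambda\in\R^d$, a \emph{$\lambda$-minimizer} minimizes $f(\mu)-\la\lambda,v(\mu)\ra$ over translation-invariant laws with $f<\infty$. For laws on pairs we use the same definitions, adding the two energies and the two fluxes and taking the joint entropy.

\begin{proposition}\label{prop:var}
(Variational principle)

(a) Every $\lambda$-minimizer, on permutations or on pairs, is Gibbs.

(b) Ergodic Gibbs measures of equal flux have equal free energy.
\end{proposition}

The next result is the core of the paper, and the only place where $d\ge2$ is used.

\begin{theorem}\label{thm:unique}
(Uniqueness criterion) Let $\mu,\mu'$ be ergodic Gibbs measures. If the law $\widetilde\Pb$ of Section~\ref{sec:moves} is Gibbs, then $\mu=\mu'$.
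\end{theorem}

Flipping infinite orbits costs no free energy. So the criterion applies to any two ergodic $\lambda$-minimizers, and this leads to our main theorem.

\begin{theorem}\label{thm:main}
(Classification) For every $v\in\R^d$ there is exactly one ergodic Gibbs measure $\mu_v$ of flux $v$. There are no other ergodic Gibbs measures, and every translation-invariant Gibbs measure is a mixture of the $\mu_v$. Moreover, $\mu_v$ is the only measure attaining $s(v)$, and $s$ is strictly convex.
\end{theorem}

Theorem~\ref{thm:main} does not describe Gibbs measures that lack translation invariance, and it does not assert that $\mu_v$ has a trivial tail. Its proof uses the positivity of all jump weights, so it does not cover the dimer model of \cite{CSW}.

Finally, we return to finite volumes. Let $\pi_L$ be the measure \eqref{model} on permutations of the torus $(\Z/L\Z)^d$, with each jump represented by a vector of $\La_L$, as in \cite{Betz}. Repeating the jumps periodically makes $\pi_L$ a translation-invariant law on permutations of $\Z^d$.

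\begin{theorem}\label{thm:limit}
(Thermodynamic limit) As $L\to\infty$, the measures $\pi_L$ converge to $\mu_0$, and $L^{-d}\log Z(\La_L,\La_L)\to-s(0)$. This limit is a continuously differentiable function of $\alpha\in(0,\infty)$.
\end{theorem}

\subsection{Proofs of main theorems}\label{sec:proofs}

We first state a technical result, proved in Section~\ref{app:patch}. It says that boundary conditions matter only through their flux.

\begin{lemma}\label{lem:bc}
Let $\mu,\mu'$ be ergodic laws on sublinear permutations, with finite second moments and equal flux. Then
\[
\limsup_{L\to\infty}\ -L^{-d}\,\Ex_\mu\log Z(\La_L,\si(\La_L))\le f(\mu').
\]
\end{lemma}

The proofs of Propositions~\ref{prop:jumps} and~\ref{prop:var} are in Sections~\ref{app:jumps} and~\ref{app:var}.

\subsubsection{Proof of Theorem~\ref{thm:unique}}

Suppose that $\mu\ne\mu'$. Being ergodic, they are mutually singular. Let $N$ be the number of infinite orbits of $\tau$. On $\{N=0\}$ we have $\omega^*=\omega$, so \eqref{star} and singularity give $\Pb(N=0)=0$. We exclude the two remaining cases.

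\medskip
\noindent\textbf{Case 1: $\Pb(N\ge2)>0$.}
Fix a finite set $M$ of edges, an edge $e$ with row $0$, and $k\in\R^d$. Put
\[
\Phi=\one\{M\subseteq\si\cap\si'\}\big(\one\{e\in\si\}-\one\{e\in\si'\}\big),\qquad \Phi_x=\Phi\circ\theta_x .
\]
Flipping the orbit of $x$ changes the sign of $\Phi_x$. Flipping other orbits leaves it unchanged. Consider the forward and backward averages
\[
\chi^\pm(x)=\lim_{n\to\infty}\frac1n\sum_{j=1}^{n}\Phi_{\tau^{\pm j}x}\;e^{i\la k,\tau^{\pm j}x\ra}.
\]

The map $\omega\mapsto\theta_{\tau(0)}\omega$ preserves every translation-invariant law, because for bounded $h$,
\begin{equation}\label{shift}
\Ex\, h(\theta_{\tau(0)}\omega)=\sum_y\Ex\big[h(\omega)\one\{\tau(-y)=0\}\big]=\Ex\, h(\omega).
\end{equation}
Adjoin an independent uniform point $\zeta$ of the unit circle. The map $(\omega,\zeta)\mapsto(\theta_{\tau(0)}\omega,\zeta e^{i\la k,\tau(0)\ra})$ is invertible and preserves the measure. Birkhoff's theorem, applied to $\zeta\Phi$ for this map and its inverse, shows that $\chi^+(0)$ and $\chi^-(0)$ exist and agree almost surely. By translation invariance,
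\begin{equation}\label{twosided}
\chi^+(x)=\chi^-(x)=:\chi(x)\quad\text{for all }x,
\end{equation}
almost surely under both $\Pb$ and $\widetilde\Pb$.

Suppose that $x$ and $y$ lie on different infinite orbits, and swap $\si$ at $x,y$. The new orbit of $x$ has the past of $x$ and the future of $y$. Only finitely many $\Phi_z$ change. So the new values of $\chi^-(x)$ and $\chi^+(x)$ are $\chi(x)$ and $\chi(y)$. Since $\widetilde\Pb$ is Gibbs, the swap preserves its null sets, by \eqref{cov}. Hence \eqref{twosided} forces $\chi$ to take the same value on all infinite orbits, $\widetilde\Pb$-almost surely. But passing from $\Pb$ to $\widetilde\Pb$ multiplies these values by independent signs. Therefore
\begin{equation}\label{chizero}
\chi=0\ \text{ on every infinite orbit, $\Pb$-almost surely on }\{N\ge2\}.
\end{equation}

The product $\Pb$ need not be ergodic, so we use eigenfunctions. Let $\cK$ and $\cK'$ be the $\sigma$-fields generated by the eigenfunctions of the shifts for $\mu$ and $\mu'$. These eigenfunctions have constant modulus, and they span $L^2(\cK)$ and $L^2(\cK')$. It is standard that every invariant event of $\mu\otimes\mu'$ belongs to $\cK\otimes\cK'$, up to null sets. (Its indicator is the kernel of a compact operator that intertwines the shifts. The spaces belonging to nonzero singular values are finite-dimensional and invariant, hence spanned by eigenfunctions.) This applies to $\{N\ge2\}$.

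Let $g,g'$ be eigenfunctions and $G=g(\si)g'(\si')\one\{N\ge2\}$. Choose $k$ so that $G\circ\theta_y=e^{i\la k,y\ra}G$ for all $y$. Let $U$ be the event that the orbit of $0$ is infinite. Iterating \eqref{shift}, averaging, and using \eqref{chizero},
\[
\Ex[G\Phi\one_U]=\Ex[G\chi(0)\one_U]=0 .
\]

Next consider the involution that flips the orbit of $0$ when this orbit is finite. It preserves $\Pb$, $N$ and $U$, and it reverses the sign of $\Phi$ on $U^c$. It also preserves $g(\si)$ and $g'(\si')$ almost surely. Indeed, let $g$ have frequency $k_0$, and let $h$ be a bounded function of finitely many jumps with $\|g-h\|_2\le\ep$. The averages $L^{-d}\sum_{y\in\La_L}e^{-i\la k_0,y\ra}h\circ\theta_y$ stay within $\ep$ of $g$ in $L^2$. The effect of a finite modification on them tends to zero. So the involution changes $g$ by at most $2\ep$ in $L^2$, and $\ep$ is arbitrary. It follows that $\Ex[G\Phi\one_{U^c}]=0$.

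We have shown that $\Ex[\Phi\mid\cK\otimes\cK']=0$ on $\{N\ge2\}$. Let $a=\mu(\cdot\mid\cK)$ and $b=\mu'(\cdot\mid\cK')$, and write $a[M]$, $b[M]$ for the probabilities of containing $M$. Then, on $\{N\ge2\}$,
\[
a[M\cup\{e\}]\;b[M]=a[M]\;b[M\cup\{e\}] .
\]
By translation invariance this holds for every edge $e$ and every finite $M$. Induction on $|M|$ gives $a[M]=b[M]$ for all $M$; when both vanish for some $M$, they vanish for all larger sets. Thus $a=b$ with positive probability. However, a set of $\mu$-measure one and $\mu'$-measure zero almost surely has $a$-measure one and $b$-measure zero. This is a contradiction.

\medskip
\noindent\textbf{Case 2: $N=1$ almost surely.}
Let $\Gamma$ be the infinite orbit. For $x,y\in\Gamma$, write $x\prec y$ if $y=\tau^nx$ for some $n\ge1$. We will show that, among three distant places, $\Gamma$ rarely visits any one between the other two, which is absurd.

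Choose $K$ so that, with probability at least $5/6$, some $x\in\Gamma$ has both $x$ and $\si(x)$ in $[-K,K]^d$. Then fix $\delta>0$. By singularity, there are a finite set $B\supseteq[-K,K]^d\cap\Z^d$ and an event $A$ depending only on $\si_B$, with $\mu(A)\le\delta$ and $\mu'(A)\ge1-\delta$. Let $A_z=\theta_z^{-1}A$. Let $B^+$ consist of $B$ and its nearest neighbours, and let $I_z$ be the smallest interval of $\Gamma$ containing $\Gamma\cap(B^++z)$. Define $G_z$ to be the event that $N=1$ and:
\begin{enumerate}
\item[(i)] $\si\notin A_z$, \ $\si'\in A_z$, \ $\si^*\in A_z$ and $\si'^*\notin A_z$;
\item[(ii)] $I_z$, and all finite orbits meeting $B^++z$, lie within $\ell_\infty$-distance $R$ of $z$.
\end{enumerate}
The sets in (ii) are finite. By \eqref{star}, we can therefore fix $R$ so that $\Pb(G_z^c)\le5\delta$, and then this holds for all $z$. Note that (i) forces $\Gamma$ to meet $B+z$.

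Fix edges $e=(x,c)$ and $e'=(y,c')$ with $c\ne c'$ and $|x-y|_\infty\ge4R+4$. Call $z$ \emph{far} if its $\ell_\infty$-distance to both $x$ and $y$ exceeds $R$. Put
\[
E=\{e,e'\in\si,\ x\prec y\},\qquad p=\Pb(E),\qquad q(z)=\Pb(E,\ I_z\ne\emptyset,\ x\prec I_z\prec y).
\]
\begin{equation}\label{claim}
\textbf{Claim.}\qquad \min\{q(z),\,p-q(z)\}\le15\delta\quad\text{for every far }z.
\end{equation}

\noindent\emph{Proof of Claim~\eqref{claim}.}
Let $\hat E=\{\si(x)=c',\ \si'(y)=c\}$. For $i,j\in\{0,1\}$ put
\[
p_{ij}=\Pb\big(\hat E,\ \one_{A_z}(\si)=i,\ \one_{A_z}(\si')=j\big).
\]
Since $\si$ and $\si'$ are independent,
\begin{equation}\label{rankone}
p_{10}\,p_{01}=p_{00}\,p_{11}.
\end{equation}
Let $\kappa>0$ be the weight of the two edges $(x,c'),(y,c)$ divided by the weight of $e,e'$. It may be very small, but it will cancel.

We first bound the left side of \eqref{rankone} from below. On $E$, swap $\si$ at $x,y$. This cuts the finite orbit $J=\{\tau x,\dots,y\}$ out of $\Gamma$. Then flip $J$. The resulting map from $E$ to $\hat E$ is injective, with weight ratio $\kappa$. On $G_z$, the interval $I_z$ contains neither $x$ nor $y$, so it lies inside $J$ or is disjoint from $J$. On the rows $B+z$, the image agrees with $\omega^*$ in the first case and with $\omega$ in the second. By (i) and \eqref{cov},
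\begin{equation}\label{lower}
p_{10}\ge\kappa\,(q(z)-5\delta),\qquad p_{01}\ge\kappa\,(p-q(z)-5\delta).
\end{equation}

For the right side, take $\hat\omega\in\hat E$ with one infinite orbit. Delete its edge $(x,c')$ of the first colour and its edge $(y,c)$ of the second. Now $x,y,c,c'$ have degree one, and all other vertices have degree two. At most two of the four lie on infinite paths, because $\hat\omega$ had only one infinite component. So some finite path $\Pi$ joins two of them; choose it by a fixed rule.

Orient edges of the first colour from row to column, and edges of the second colour from column to row. This shows that $\Pi$ starts in $\{y,c'\}$ and ends in $\{x,c\}$. Exchange the colours along $\Pi$. Before the exchange, $x$ and $c$ lacked different colours, so now they lack the same colour. The same is true of $y$ and $c'$. Inserting $e$ and $e'$ in the missing colours gives a pair of permutations $\omega$. The map $\hat\omega\mapsto\omega$ has weight ratio $1/\kappa$. It is at most four-to-one, since it can be undone once the endpoints of $\Pi$ are known.

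Suppose that $\omega\in G_z$. The component of $\omega$ containing $\Pi$ also contains $x$. If this component is finite, it avoids $B+z$ by (ii). If it is infinite, then $\Pi$ contains all of $I_z$ or none of it, because $x,y\notin I_z$. In both cases $\hat\omega$ agrees on $B+z$ with $\omega$ or with $\omega^*$. By (i), exactly one of its two permutations lies in $A_z$. So the configurations counted by $p_{00}+p_{11}$ are mapped into $G_z^c$, and \eqref{cov} gives
\[
p_{00}+p_{11}\le4\kappa\,\Pb(G_z^c)\le20\kappa\delta .
\]
By \eqref{rankone}, $\min\{p_{10},p_{01}\}\le10\kappa\delta$. Together with \eqref{lower}, this proves the claim.

\medskip
We now let $z$ vary. If $z,z'$ are far neighbours, then on $G_z\cap G_{z'}$ the intervals $I_z$ and $I_{z'}$ intersect and avoid $x,y$. Hence $|q(z)-q(z')|\le10\delta$. Also $q(z)\to0$ as $|z|\to\infty$, because $J$ is finite. Since $d\ge2$, the set of far points is connected.

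If $p>40\delta$, the two ranges $q\le15\delta$ and $q\ge p-15\delta$ allowed by \eqref{claim} are more than $10\delta$ apart. So $q$ stays in the first range. If $p\le40\delta$, then $q\le p\le40\delta$. In either case,
\begin{equation}\label{between}
q(z)\le40\delta\quad\text{for every far }z.
\end{equation}

Take $z_1,z_2,z_3$ at mutual $\ell_\infty$-distances at least $4R+4+2K$. With probability at least $1/2-15\delta$, the following holds for all three indices: $G_{z_i}$ occurs, and some $x_i\in I_{z_i}$ has $x_i,\si(x_i)\in z_i+[-K,K]^d$. The three intervals are then disjoint, so one lies between the other two. There are six orders, and at most $(2K+1)^{4d}$ choices of the edges $(x_i,\si(x_i))$ for the two outer intervals. By \eqref{between},
\[
1/2-15\delta\le240\,(2K+1)^{4d}\,\delta .
\]
As $K$ was chosen before $\delta$, this fails for small $\delta$. \qed

\subsubsection{Proof of Theorem~\ref{thm:main}}

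We first show that two ergodic $\lambda$-minimizers $\mu,\mu'$ coincide. They are Gibbs by Proposition~\ref{prop:var}(a). By subadditivity of entropy, $\Pb=\mu\otimes\mu'$ is a $\lambda$-minimizer on pairs. Flips do not change the total energy or the total flux, so it remains to compare entropies.

Let $\tilde\omega$ be the randomly flipped pair and let $\La=\La_L$. Join two rows of $\La$ if they share a column. The resulting classes are determined by $\tilde\omega_\La$. Each class is either a whole finite orbit, which was not flipped, or a segment of an orbit that ends at a row $x$ with $\tau x\notin\La$. One bit per segment therefore recovers $\omega_\La$ from $\tilde\omega_\La$, and
\[
\Ent(\omega_\La)\le\Ent(\tilde\omega_\La)+\log 2\sum_{x\in\La}\Pb(\tau x\notin\La)=\Ent(\tilde\omega_\La)+o(L^d).
\]
So $\widetilde\Pb$ is a $\lambda$-minimizer as well, and hence Gibbs. Theorem~\ref{thm:unique} gives $\mu=\mu'$.

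By Lemma~\ref{lem:f}, almost all ergodic components of a $\lambda$-minimizer are $\lambda$-minimizers. Thus each $\lambda$ has at most one minimizer, and it is ergodic.

The function $s$ is convex because $f$ is affine. It is finite because mixtures of the translations $x\mapsto x+u$, $u\in\Z^d$, realize every flux. Given $v$, let $\lambda$ be a subgradient of $s$ at $v$. By Lemma~\ref{lem:f}, some measure $\mu_v$ attains $s(v)$. It is a $\lambda$-minimizer, so it is unique, ergodic and Gibbs. If $s$ were affine on a segment, a subgradient at the midpoint would have two distinct minimizers. Hence $s$ is strictly convex.

Let $\mu$ be any ergodic Gibbs measure. By Proposition~\ref{prop:jumps}, it has a finite second moment, and hence a flux $v$. Proposition~\ref{prop:var}(b) gives $f(\mu)=f(\mu_v)$, so $\mu=\mu_v$. Finally, the ergodic components of a translation-invariant Gibbs measure are Gibbs, since invariant events agree almost surely with tail events \cite[Chapter 14]{Geo}. \qed

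\subsubsection{Proof of Theorem~\ref{thm:limit}}

The function $s$ is even and strictly convex, so $\mu_0$ is the unique minimizer of $f$. Write $Z_L=Z(\La_L,\La_L)$. Tile $\Z^d$ by translates of $\La_L$, sample $\gamma_{\La_L,\La_L}$ independently in each tile, and apply a uniform random shift in $\La_L$. This shows $s(0)\le-L^{-d}\log Z_L$. Lemma~\ref{lem:bc}, applied to the identity permutation and $\mu_0$, gives the reverse bound in the limit.

Distances on the torus are no larger than in the box, so $F_{\La_L}(\pi_L)\le-\log Z_L$. The superadditivity in the proof of Lemma~\ref{lem:f} then gives $\limsup_L k^{-d}F_{\La_k}(\pi_L)\le s(0)$ for each $k$. As in that proof, $(\pi_L)$ is tight, and every limit point is a law on permutations with $f\le s(0)$. So every limit point equals $\mu_0$.

For the last assertion, write $f_\alpha$ for $f$, let $\nu_\alpha$ be its minimizer, and put $\mathcal E(\mu)=\Ex_\mu|\eta(0)|^2$. The function $\alpha\mapsto\min f_\alpha$ is concave, with supergradient $\mathcal E(\nu_\alpha)$. It suffices to show that this supergradient is continuous.

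Let $\alpha_n\to\alpha$. Since $\min f_{\alpha_n}\le0$, Lemma~\ref{lem:f} bounds $\mathcal E(\nu_{\alpha_n})$. Hence $f_\alpha(\nu_{\alpha_n})\to\min f_\alpha$, and $\nu_{\alpha_n}\to\nu_\alpha$ by compactness and uniqueness. Now $f_\alpha=f_{\alpha/2}+(\alpha/2)\mathcal E$, and both terms are lower semicontinuous. Their sum converges to its value at $\nu_\alpha$, so each term does. \qed

\appendix
\section{Proofs and technical results}

\subsection{Technical lemmas}

\begin{lemma}\label{lem:f}
(Free energy) The limit $f$ exists, is affine, and is the average of its values on the ergodic components. It satisfies
\[
f(\mu)\ge(\alpha/2)\,\Ex|\eta(0)|^2-\log z_{\alpha/2}.
\]
Its sublevel sets are compact, and the flux is continuous on them.
\end{lemma}

\begin{proof}
A jump with finite second moment has finite entropy, so the first assertions are the usual properties of specific entropy.

The quantity $F_\La+|\La|\log z_\alpha$ is the relative entropy of $\eta_\La$ with respect to independent jumps with weights $e^{-\alpha|u|^2}/z_\alpha$. It is nonnegative, superadditive in $\La$, and lower semicontinuous. Hence $f=\sup_LL^{-d}F_{\La_L}$ is lower semicontinuous. The lower bound follows from $L=1$ and $\Ent(\eta(0))\le(\alpha/2)\Ex|\eta(0)|^2+\log z_{\alpha/2}$.

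On sublevel sets, this bound gives tightness and uniform integrability of $\eta(0)$. Under a limit law, $\si$ is injective. It is also onto, since $\sum_x\Pb(\si(x)=0)=\sum_x\Pb(\eta(0)=-x)=1$.
\end{proof}

For finitely supported measures on $\Z^d$ of equal mass, let $W^2$ be the least quadratic cost of transporting one to the other. Then $W$ satisfies the triangle inequality. We identify sets with their counting measures. For two sets, an optimal transport can be taken to be a bijection, by the Birkhoff--von Neumann theorem. Below, $C$ depends only on $d$.

\begin{lemma}\label{lem:flat}
(Uncrossing along lines) Let $Q$ be a lattice cube of side $\ell$, and let $r:Q\to[-1,\infty)$ have average $\bar r$. Then
\[
W^2(1+r,1+\bar r)\le C\Big(\ell\sum_Q|r|+\ell^2\sum_Qr^2\Big).
\]
\end{lemma}

\begin{proof}
First consider a line of $\ell$ sites, and put $a=\sum|r|$. By \eqref{swap}, an optimal transport is monotone. In particular, no gap between neighbours is crossed in both directions. The mass crossing a gap is then the modulus of a partial sum of $r-\bar r$, so it is at most $2a$. The total of mass times distance is therefore at most $2a\ell$.

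If mass moves from $i$ to $j$, then all mass delivered strictly between them crosses the first gap from $i$ towards $j$. So $(|i-j|-1)(1+\bar r)\le2a$. If $\bar r\ge-1/2$, this gives $|i-j|\le1+4a$. Otherwise $|i-j|\le\ell\le2a$. The cost is thus at most $2a\ell(1+4a)\le2\ell\sum|r|+8\ell^2\sum r^2$.

In a cube, average $r$ over one coordinate at a time. Neither $\sum|r|$ nor $\sum r^2$ increases, and the triangle inequality completes the proof.
\end{proof}

The next lemma compares the images of $\La=\La_L$ under two sublinear permutations $\si,\si'$. It plays the role of the patching theorem of \cite{CSW}. Let $\varphi:\R^d\to[0,1]$ be smooth, with compact support in $(-1/2,1/2)^d$. Put $\varphi_L(x)=\varphi(x/L)$ and
\[
\rho(y)=L\big[\varphi_L(\si'^{-1}y)-\varphi_L(\si^{-1}y)\big].
\]
Let $m$ be an integer so large that the support of $\varphi$ lies in the open centred cube of side $1-1/m$. Put $\ell=\lfloor L/m\rfloor$, and divide $Q=\La_{(m-1)\ell}$ into cubes of side $\ell$. Let $\bar\rho$ equal the average of $\rho$ on each of these cubes, and zero outside $Q$. Write $\Av$ for the average over $\La$, and let $\psi(t)=t^{1/2}+t^{1/4}$.

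\begin{lemma}\label{lem:patch}
(Patching) For all sufficiently large $L$, the function $\rho$ vanishes outside $Q$, we have $Q\subseteq\si(\La)$, and
\begin{equation}\label{patch}
L^{-d/2}\,W(\si(\La),\si'(\La))\le\Big(\Av\big[(1-\varphi_L)|\si-\si'|^2\big]\Big)^{1/2}+C\psi\big(m^{-2}\Av\rho^2\big)+C\psi\big(\Av\bar\rho^2\big).
\end{equation}
\end{lemma}

\begin{proof}
The first two assertions follow from sublinearity. Start with the measure $\one_{\si'(\La)}$. For each $x\in\La$, move mass $1-\varphi_L(x)$ from $\si'(x)$ to $\si(x)$. This accounts for the first term, and produces $\one_{\si(\La)}+\rho/L$. On $Q$ this measure equals $1+\rho/L$, and $\sum\rho=0$. Apply Lemma~\ref{lem:flat} in each small cube to pass to $1+\bar\rho/L$. Then apply it in $Q$ to pass to $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:jumps}}\label{app:jumps}

(a) Let $D_{x,u}$ be the event that $\eta(x)=u$ and some $y$ is as in Lemma~\ref{lem:step}. That lemma and \eqref{cov} give
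\[
\Pb(D_{x,u})\le C|u|^de^{-\alpha|u|^2/5}.
\]
Fix $\ep>0$. The bound is summable over pairs with $u\ne0$ and $|u|\ge\ep|x|$. So almost surely only finitely many of these events occur.

Choose $K$ with $\Pb(|\eta(0)|\le K)>0$. Apply the pointwise ergodic theorem to dilates of finitely many small boxes. It shows that almost surely, for all large $t$, every ball of radius $t/16$ centred within $(1+1/\ep)t$ of the origin contains a site $y$ with $|\eta(y)|\le K$. If $|x|$ is large and $u=\eta(x)$ satisfies $|u|\ge\ep|x|$, take $t=|u|$ and the centre $x+u/2$. Then $D_{x,u}$ occurs. So there are only finitely many such $x$.

\medskip
(b) The argument is in the spirit of the energy comparisons for optimal transport in \cite{GO}. Suppose that the second moment is infinite. Then $e_L:=\Av|\eta|^2\to\infty$ almost surely. Write $W_L=W(\La,\si(\La))$. Since $Z(\La,\si(\La))\ge e^{-\alpha W_L^2}$, the Gibbs property gives
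\[
\Ex\exp\big(\alpha(1-\ep)H_\La(\si)-\alpha W_L^2\big)\le z_{\alpha\ep}^{L^d}
\]
for each $\ep\in(0,1)$. By Markov's inequality and the Borel--Cantelli lemma, $(1-\ep)H_\La\le W_L^2+O(L^d)$ almost surely. Hence
\begin{equation}\label{nearopt}
\liminf_L\ W_L^2/H_{\La_L}\ge1 .
\end{equation}

Apply Lemma~\ref{lem:patch} with $\si'$ the identity and a fixed $\varphi$ equal to $1$ on $[-1/4,1/4]^d$. We have $|\rho(y)|\le C|y-\si^{-1}y|$, and $\rho$ is supported in $\si(\La)$. So $\Av\rho^2\le Ce_L$ and $|\bar\rho|\le Cm^d\Av|\eta|$. For every $K$,
\[
\Av|\eta|\le K+\big(e_L\Av\one\{|\eta|>K\}\big)^{1/2},
\]
and the ergodic theorem gives $\Av|\eta|=o(e_L^{1/2})$. Dividing \eqref{patch} by $e_L^{1/2}$ and using \eqref{nearopt},
\[
1\le\liminf_L\big(1-H_{\La_{L/2}}/H_{\La_L}\big)^{1/2}+C/m .
\]
Since $m$ is arbitrary, $H_{\La_{L/2}}/H_{\La_L}\to0$. So $H_{\La_L}$ grows faster than every power of $L$ along $L=2^j$. This contradicts (a), which gives $H_{\La_L}=o(L^{d+2})$. \qed

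\subsection{Proof of Lemma~\ref{lem:bc}}\label{app:patch}

Take independent $\si\sim\mu$ and $\si'\sim\mu'$, with jumps $\eta$ and $\eta'$. Put $T=\si(\La)$ and $T'=\si'(\La)$. We first prove
\begin{equation}\label{twosmall}
\Ex\,W^2(T,T')=o(L^d)\qquad\text{and}\qquad\Ent(T')=o(L^d).
\end{equation}

By translation invariance, $\si^{-1}y-y$ has the law of $-\eta(0)$. As the fluxes agree, $\xi(y)=\si'^{-1}y-\si^{-1}y$ is a difference of two ergodic fields with the same mean. Taylor's formula gives
\[
\rho(y)=\la\nabla\varphi(y/L),\xi(y)\ra+O\Big(L^{-1}\big(|\si^{-1}y-y|^2+|\si'^{-1}y-y|^2\big)\Big).
\]
Approximate $\nabla\varphi$ by step functions and use the mean ergodic theorem. For fixed $\varphi$ and $m$, this shows that $\Av\bar\rho^2\to0$ in probability. Next, $\Ex\Av\rho^2$ is bounded in terms of $\varphi$ and the second moments. Finally,
\[
\Ex\Av\big[(1-\varphi_L)|\si-\si'|^2\big]\to\Ex|\eta(0)-\eta'(0)|^2\,\Big(1-\int\varphi\Big).
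\]
In \eqref{patch}, let $L\to\infty$, then $m\to\infty$, and then $\int\varphi\to1$. We obtain $L^{-d}W^2(T,T')\to0$ in probability. These variables are bounded by $\Av|\eta-\eta'|^2$, which is uniformly integrable. This proves the first part of \eqref{twosmall}.

For the second part, let $p_y=\Pb(y\in T'\triangle\La)$. A Bernoulli variable with mean $p$ has entropy at most $(1+t)p+e^{-t}$, for every $t\ge0$. Take $t=K+\operatorname{dist}(y,\La)$ and sum over $y$. Since $|\La\setminus T'|=|T'\setminus\La|$,
\[
\Ent(T')\le2\sum_{x\in\La}\Ex\big[(1+K+|\eta'(x)|)\,\one\{\si'(x)\notin\La\}\big]+Ce^{-K}L^d .
\]
The sum is $o(L^d)$ by dominated convergence, and $K$ is arbitrary.

Given $(T,T')$, choose an optimal bijection $\beta:T'\to T$. Then $\beta\circ\si'_\La$ is a random bijection from $\La$ to $T$. Its conditional law has nonnegative relative entropy with respect to $\gamma_{\La,T}$. As $T$ is independent of $\si'$, averaging gives
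\[
-\Ex\log Z(\La,T)\le\alpha\,\Ex H_\La(\beta\circ\si')-\Ent(\si'_\La\mid T').
\]
We have $H_\La(\beta\circ\si')^{1/2}\le H_\La(\si')^{1/2}+W(T,T')$ and $\Ex H_\La(\si')=O(L^d)$. By \eqref{twosmall} and Cauchy--Schwarz, the right side is at most $F_\La(\mu')+o(L^d)$. \qed

\subsection{Proof of Proposition~\ref{prop:var}}\label{app:var}

(a) We adapt the classical argument of Lanford and Ruelle \cite{LR}. We write it for one permutation; for pairs, use the product of the two kernels $\gamma$.

Suppose that $\mu$ is translation-invariant with $f(\mu)<\infty$, and is not Gibbs. Then the Gibbs property fails for some cube $B$. The set $\si(B)$ is determined by $\si_{B^c}$, and given this set, $\si_B$ has finitely many possible values. By martingale convergence, there is a cube $B'\supseteq B$ with
\[
\delta:=\Ex\,\KL\Big(\operatorname{law}\big(\si_B\mid\si(B),\si_{B'\setminus B}\big)\ \Big\|\ \gamma_{B,\si(B)}\Big)>0 .
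\]
Tile $\Z^d$ by translates of $B'$, and let $B_i$ be the corresponding translates of $B$. Resample each $\si_{B_i}$ independently from $\gamma_{B_i,\si(B_i)}$, and call the resulting law $\nu$. The sum of the jumps in each tile is unchanged.

Let $\La$ be a union of tiles. Let $Y$ record the sets $\si(B_i)$ for these tiles, together with the jumps from the remaining rows of $\La$. The law of $Y$ is the same under $\mu$ and $\nu$. The chain rule for entropy gives
\[
F_\La(\mu)-F_\La(\nu)=\Ex\,\KL\Big(\operatorname{law}\big((\si_{B_i})_i\mid Y\big)\ \Big\|\ \bigotimes_i\gamma_{B_i,\si(B_i)}\Big)\ge\frac{\delta\,|\La|}{|B'|}.
\]
The inequality uses superadditivity of relative entropy with respect to a product measure, followed by convexity.

Average $\nu$ over the shifts in $B'$. Since $F_\La$ is convex, the result is a translation-invariant law with flux $v(\mu)$ and free energy at most $f(\mu)-\delta/|B'|$. So $\mu$ is not a $\lambda$-minimizer.

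\medskip
(b) If $\mu$ is Gibbs with finite second moment, then
\[
F_\La(\mu)\le\alpha\,\Ex H_\La(\si)-\Ent(\si_\La\mid\si(\La))=-\Ex\log Z(\La,\si(\La)).
\]
Let $\mu,\mu'$ be ergodic Gibbs measures of equal flux. By Proposition~\ref{prop:jumps}, Lemma~\ref{lem:bc} applies to them and gives $f(\mu)\le f(\mu')$. Exchanging their roles gives equality. \qed

\end{document}
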